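\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\begin{document}

\title{Character decomposition of nested percolation hulls on a cylinder,
and the one-arm probability on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For critical bond percolation on an infinite square-lattice cylinder of any
even circumference $L$, we determine the law of the number of hulls that
surround a given point. This law is decomposed into characters $K_k$, which we
show to be, up to normalisation, the coefficients of the characteristic
polynomial of the $L\times L$ Pascal matrix. This proves a conjecture made by
Mitra and Nienhuis in 2004. From the large-$L$ behaviour we deduce that in
critical bond percolation on $\mathbb Z^2$ the probability of an open path from
the origin to distance $R$ lies between two constant multiples of $R^{-5/48}$.
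\end{abstract}

\section{Introduction}

Critical bond percolation on the square lattice, which is the case $Q=1$ of the
Potts model, can be described through the hulls of its clusters. These form a
gas of non-intersecting loops of weight one \cite{baxter}. Wrap the lattice
diagonally around an infinite cylinder of even circumference $L=2n$, fix a
vertex $o$, and let $N$ be the number of contractible loops that enclose $o$.
The subject of this article is the generating function
\begin{equation}
 F_L(\xi)={\mathbb E}\,\xi^N=\sum_{m\geq0}Z_m\,\xi^m ,
 \qquad Z_m={\mathbb P}(N=m),\qquad \xi=2\cos\theta .
\end{equation}
In particular, $Z_0$ is the probability that the cluster of $o$ winds around
the cylinder.

On the basis of exact data for small $L$, Mitra and Nienhuis \cite{MN}
conjectured that
\begin{equation}
 F_L(2\cos\theta)=\frac{\det\left(e^{i\theta/2}\,\Pi+e^{-i\theta/2}I\right)}
 {\det\left(e^{i\pi/6}\,\Pi+e^{-i\pi/6}I\right)} ,
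 \qquad \Pi=\left[\binom{i+j}{i}\right]_{0\leq i,j<L} .
 \label{main}
\end{equation}
The denominator, which we call $A_L$, takes the values $4,100,19600,\ldots$ It
is the square of the number of half-turn symmetric alternating sign matrices of
size $L$ \cite{CEKZ,MN}, a fact that we shall not need. We know of no earlier
proof of Eq.~(\ref{main}).

Our first goal is to prove Eq.~(\ref{main}) for all even $L$, together with an
extension to inhomogeneous cylinders. Our second goal is to deduce from it that
\begin{equation}
 F_L(\xi)\asymp L^{\frac1{12}-\frac{3\theta^2}{4\pi^2}}
 \qquad\mbox{for every fixed }\xi>-1 .
 \label{asym}
\end{equation}
Here $0\leq\theta<2\pi/3$ if $\xi\leq2$, and $\theta$ is purely imaginary if
$\xi>2$. The sign $\asymp$ means that the ratio of the two sides stays between
two positive constants. The case $\xi=0$ will imply that, for bond percolation
on $\mathbb Z^2$ at $p=1/2$,
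\begin{equation}
 \varrho(R):={\mathbb P}(\mbox{the origin is connected to distance }R)
 \asymp R^{-5/48} .
 \label{onearm}
\end{equation}

These exponents were predicted by Coulomb gas arguments \cite{nijs,MN}. For
site percolation on the triangular lattice, Lawler, Schramm and Werner
\cite{LSW} proved that the one-arm probability is $R^{-5/48+o(1)}$, and the
nesting exponents follow from Ref.~\cite{SSW}. On that lattice the $o(1)$ has
been removed for half-plane and polychromatic arm events \cite{DGLZ}. On the
square lattice, Ikhlef and Ponsaing \cite{IP} obtained the boundary exponent
$1/3$ from an exact formula on a strip. The recent proof that the six-vertex
height function converges to the Gaussian free field \cite{DKLM} gives access
to bulk exponents as well, so we claim no priority for the value $5/48$ itself.
An exponent read off from a scaling limit leaves a factor $R^{o(1)}$
undetermined, however, and Eq.~(\ref{onearm}) removes that factor.

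Eq.~(\ref{main}) has a parallel in the treatment of the toroidal Potts model by Richard and
Jacobsen \cite{RJ}. They fix the number of topologically non-trivial clusters,
pass from the resulting restricted partition functions to {\em characters} by
counting the markings compatible with each configuration, and finally invert
this relation. The characters are the simpler objects, being traces. Similar characters
can be defined for the loops that become non-trivial once the cylinder is punctured at
$o$. The characters again turn out to be traces, this time of the exterior
powers of $\Pi$.

To compute them we let the weights depend on the column, following Di Francesco
and Zinn-Justin \cite{DZ}. The polynomial ground state that we need was studied
in Refs.~\cite{DZZ,KP}, and we rederive its properties. Ground states of two
half-systems have been paired before, to compute boundary observables and
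currents on a strip \cite{IP,GNP}. Two complications arise in the present case.
The usual recursion relations leave one constant undetermined at each size, and
we fix it by a factorisation property. Moreover, no product formula is known
for the determinant (\ref{main}) at $\theta=\pi/2$, so its asymptotics must be
found analytically.

The article is organised as follows. Section~\ref{sec2} introduces the transfer
matrix and the characters. In section~\ref{sec3} we compute the characters and
obtain Eq.~(\ref{main}). Section~\ref{sec4} contains the proofs of
Eqs.~(\ref{asym}) and (\ref{onearm}).

\section{Preliminaries}
\label{sec2}

\subsection{Definition of the $Z_m$}

Divide the cylinder $({\mathbb R}/L{\mathbb Z})\times{\mathbb R}$ into unit
square tiles. Each tile carries two arcs joining the midpoints of its sides. In
a tile of type I they join left to top and bottom to right. In a tile of type
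II they join left to bottom and top to right. The tiles are independent, and
those of column $j$ are of type I with probability $p_j\in(0,1)$.

Colour the corners of the tiles black and white as on a chessboard, and call a
diagonal of a tile {\em open} if no arc crosses it. When all $p_j=1/2$, the
open black diagonals form critical bond percolation on the square lattice, and
the arcs assemble into the hulls of its clusters. This is the {\em homogeneous}
case, to which Eqs.~(\ref{main}) and (\ref{asym}) refer. We take for $o$ a black
corner between columns $L$ and $1$, and define $N$, $Z_m$ and $F_L$ as above
for any $p_j$.

A row in which the two types alternate contains an open zigzag going around the
cylinder. Such rows, with zigzags of either colour, occur almost surely
infinitely often in both directions. Hence all loops and clusters are finite.

Throughout we write
\begin{equation}
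 \omega=e^{i\pi/6},\qquad q=\omega^4=e^{2\pi i/3},\qquad X=e^{i\theta/2},
\end{equation}
so that $\xi=X^2+X^{-2}$, and $\xi=1$ when $X=\omega$. We also set
\begin{equation}
 \ell(z,w)=qz-q^{-1}w,\qquad r(z,w)=\frac{\ell(w,z)}{\ell(z,w)},\qquad
 1-r(z,w)=\frac{w-z}{\ell(z,w)} .
\end{equation}
The probabilities are parametrised as
\begin{equation}
 p_j=r(-q,z_j)=\frac12-\frac{\sqrt3}2\tan\frac{\arg z_j}2,
 \qquad |z_j|=1,\quad |\arg z_j|<\frac\pi3 .
\end{equation}
Such points $z=(z_1,\ldots,z_L)$ are called {\em physical}. The homogeneous
case is $z=(1,\ldots,1)$, and replacing $z_j$ by $1/z_j$ replaces $p_j$ by
$1-p_j$.

\subsection{Structure of the transfer matrix}
\label{sec:T}

Cut the cylinder along the horizontal circle through $o$. The loops meet the
cut at $L$ {\em sites}. Between sites $i$ and $i+1$ (modulo $L$) lies {\em gap}
$i$, and $o$ is in gap $L$. Each half-cylinder is a punctured disc, whose
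configuration pairs the sites by non-crossing arcs. The isotopy class $\alpha$
of these arcs in the punctured disc is called a {\em state}.

A state is determined by its {\em heights} $h_i$, where $h_i$ is the number of
arcs separating gap $i$ from the puncture. Consecutive heights differ by $\pm1$
and the smallest one is $0$. A local maximum at $i$ corresponds to a {\em little
arch}, which joins sites $i$ and $i+1$ over gap $i$.

We consider linear combinations of states, and erase with weight one any closed
loop that is formed in a half-cylinder. For $1\leq i<L$, let $\iota_i$ insert a
little arch at sites $i,i+1$ into a state of size $L-2$, and let $\kappa_i$ join
and remove these two sites. Then $\kappa_i\iota_i=1$, and $e_i=\iota_i\kappa_i$
is the Temperley--Lieb generator. Let $\rho$ be the rotation that moves site
$i+1$ to site $i$. We put $e_L=\rho e_1\rho^{-1}$, and $\iota_L=\rho\iota_1$ is
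the insertion of a little arch over $o$. For $i$ modulo $L$, define
\begin{equation}
 R_i(z,w)=r(z,w)+\bigl(1-r(z,w)\bigr)e_i .
\end{equation}
This operator preserves the sum of the components of a vector. Since
$e_i^2=e_i$, we have $R_i(z,w)R_i(w,z)=1$.

The transfer matrix $T(z)$ adds one row to the lower half-cylinder. Its tile in
column $j$ is the operator $R(-q,z_j)$ that exchanges a horizontal line with the
vertical line $j$. Let $s_i$ transpose $z_i$ and $z_{i+1}$. The Yang--Baxter
equation \cite{baxter,DZ},
\[
 R_i(b,c)R_{i+1}(a,c)R_i(a,b)=R_{i+1}(a,b)R_i(a,c)R_{i+1}(b,c),
\]
gives $R_i(z_i,z_{i+1})T(z)=T(s_iz)R_i(z_i,z_{i+1})$. Clearly also
$\rho\,T(z)=T(z_2,\ldots,z_L,z_1)\rho$.

At a physical point $T(z)$ is stochastic, and an alternating row sends all
states to one and the same state. There is therefore a unique vector $\mu(z)$
with $T(z)\mu(z)=\mu(z)$ whose components sum to one. It is the law of the state
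of the lower half-cylinder. By Cramer's rule $\mu$ extends to a rational
function, regular at the physical points, which is still the unique solution
for generic $z$. This uniqueness shows that $\Phi=\mu$ obeys
\begin{equation}
 \Phi(s_iz)=R_i(z_i,z_{i+1})\,\Phi(z)\quad(i\bmod L),\qquad
 \Phi(z_2,\ldots,z_L,z_1)=\rho\,\Phi(z) .
 \label{exch}
\end{equation}
Reflection in the cut exchanges the two types of tile. The state of the upper
half-cylinder thus has law $\mu(z^{-1})$, where
$z^{-1}=(z_1^{-1},\ldots,z_L^{-1})$.

\subsection{Definition of the $K_k$}

Gluing two states $\alpha,\beta$ along the cut produces a collection of loops.
Let $N(\alpha,\beta)$ be the number of those that separate $o$ from both
punctures. We mark each of these loops with a sign $\pm1$, and call a marking
{\em compatible} with $k\in{\mathbb Z}$ if the signs add up to $k$. The
character $K_k$ is the expected number of compatible markings:
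\begin{equation}
 K_k=\sum_{m\equiv k\ ({\rm mod}\ 2)}\binom{m}{(m+k)/2}Z_m,
 \qquad \sum_kK_kX^{2k}=F_L(\xi) .
 \label{defK}
\end{equation}
Since $K_{-k}=K_k$, expanding $X^{2k}+X^{-2k}$ in powers of $\xi$ inverts this
relation:
\begin{equation}
 Z_m=\sum_{j\geq0}(-1)^j\,\frac{m+2j}{m+j}\binom{m+j}{j}K_{m+2j} ,
 \label{invK}
\end{equation}
where the term $m=j=0$ is to be read as $K_0$. For even $m$, the coefficients
in Eqs.~(\ref{defK}) and (\ref{invK}) are those that govern the levels $l\geq2$
in Ref.~\cite{RJ}.

All the characters are thus encoded in the symmetric bilinear form
$\langle\alpha,\beta\rangle=\xi^{N(\alpha,\beta)}$, through
\begin{equation}
 F_L(\xi)=\langle\mu(z^{-1}),\mu(z)\rangle .
 \label{pair}
\end{equation}
A loop lying in one half-cylinder never encloses $o$, and an arch at sites
$i,i+1$ can be slid across the cut when $i\neq L$. On the other hand, two little
arches over $o$ make one more loop around $o$. Hence
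\begin{equation}
 \langle\alpha,\iota_i\beta\rangle=\langle\kappa_i\alpha,\beta\rangle
 \quad(1\leq i<L),\qquad
 \langle\iota_L\alpha,\iota_L\beta\rangle=\xi\,\langle\alpha,\beta\rangle .
 \label{adj}
\end{equation}
In particular $e_i$ and $R_i$ are self-adjoint for $1\leq i<L$.

\section{Determination of the characters}
\label{sec3}

\subsection{The polynomials $\Psi_\alpha$}
\label{sec:poly}

Let $\Phi$ be any rational solution of Eq.~(\ref{exch}). We shall show that it
is fixed by a single symmetric function.

If $\alpha$ has no little arch at $i$, then
$\Phi_\alpha(s_iz)=r(z_i,z_{i+1})\Phi_\alpha(z)$. Let $\alpha_0$ be the state
with heights $h_i=|n-i|$, whose only little arch is at $L$. Then
\begin{equation}
 \Phi_{\alpha_0}=f\,\Delta,\qquad \Delta(z)=\prod_{i<j}\ell(z_i,z_j),
\end{equation}
with $f$ symmetric in all variables. The components at the rotations of
$\alpha_0$ are obtained by rotating the arguments. If $\beta$ does have a little
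arch at $i$, then Eq.~(\ref{exch}) reads
\begin{equation}
 \sum_{\gamma\neq\beta:\ e_i\gamma=\beta}\Phi_\gamma
 =\ell(z_i,z_{i+1})\,
 \frac{\Phi_\beta(z)-\Phi_\beta(s_iz)}{z_i-z_{i+1}} .
 \label{divdiff}
\end{equation}

Call $\sum_ih_i$ the {\em area} of a state. The action of $e_i$ on a state
$\gamma$ is as follows.
\begin{enumerate}
\item If $i$ is a local maximum, $\gamma$ is unchanged.
\item If $i$ is a local minimum, $h_i$ increases by $2$. When $i$ was the only
zero of $h$, all heights are then lowered by $1$, so that the new $h_i$ is $1$.
\item Otherwise the arcs ending at sites $i$ and $i+1$ are nested. The gaps
under the inner arc are lowered by $2$ and the others keep their heights, so the
area decreases.
\end{enumerate}
A state $\sigma$ that is not a rotation of $\alpha_0$ has at least two local
minima. Choose one of them, $i$, so that $h$ vanishes at some other gap, and put
$\beta=e_i\sigma$. Then $\beta$ has larger area than $\sigma$, and its height at
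$i$ is at least $2$. By the three rules, the sum in Eq.~(\ref{divdiff}) consists
of $\sigma$ and of states with larger area than $\beta$. So
Eq.~(\ref{divdiff}) determines all components by decreasing induction on the
area.

The right-hand side of Eq.~(\ref{divdiff}) is linear over symmetric functions.
Consequently
\begin{equation}
 \Phi=f\,\Psi,\qquad \Psi_{\alpha_0}=\Delta,
 \label{rigid}
\end{equation}
where the vector $\Psi=\Psi^{(L)}$ does not depend on $\Phi$. Taking
$\Phi=\mu\neq0$, we see that $\Psi$ itself obeys Eq.~(\ref{exch}).

The exponent vectors of the monomials of $\Delta$ lie in the convex hull of the
permutations of $(0,1,\ldots,L-1)$. The operation in Eq.~(\ref{divdiff})
preserves this property, since it turns a monomial of exponent $a$ into
monomials whose exponents lie on the segment from $a$ to $s_ia$. Hence each
$\Psi_\alpha$ is a homogeneous polynomial of degree $L(L-1)/2$, whose exponents
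satisfy
\begin{equation}
 a_i\leq L-1,\qquad 1\leq a_1+a_2\leq2L-3 .
 \label{degrees}
\end{equation}

We now define
\begin{equation}
 G_L(z;X)=(-3)^{-n}\,\langle\Psi(z^{-1}),\Psi(z)\rangle,\qquad G_0=1 .
\end{equation}
We have $\Psi=S\mu$, where the polynomial $S$ is the sum of the components of
$\Psi$. At physical points $\Delta\neq0$, and so $S\neq0$. Thus
Eq.~(\ref{pair}) becomes
\begin{equation}
 F_L(\xi)=G_L(z;X)/G_L(z;\omega) .
 \label{FG}
\end{equation}
The operator $R_i(z_i^{-1},z_{i+1}^{-1})$ is the inverse of $R_i(z_i,z_{i+1})$,
and both are self-adjoint for $i<L$. Therefore $G_L$ is symmetric in
$z_1,\ldots,z_L$. Moreover $(z_1\cdots z_L)^{L-1}G_L$ is a homogeneous
polynomial of degree $L(L-1)$.

For $L=2$ the two components of $\Psi$ are $\ell(z_1,z_2)$ and $\ell(z_2,z_1)$,
and $N=1$ only when both states are $\alpha_0$. This gives
\begin{equation}
 G_2=1+\frac{2+\xi}3\,d(z_1,z_2),\qquad d(z,w)=\frac zw+1+\frac wz .
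 \label{G2}
\end{equation}

\subsection{Recursion relation for $G_L$}
\label{sec:rec}

Write $y=(y_1,\ldots,y_{L-2})$ and $\Psi'=\Psi^{(L-2)}$. Since $r(q^2a,a)=0$,
Eq.~(\ref{exch}) gives $\Psi(a,q^2a,y)=e_1\Psi(q^2a,a,y)$. In other words,
there is a vector $v(a;y)$ of size $L-2$ such that
\begin{equation}
 \Psi(a,q^2a,y)=\iota_1v(a;y),\qquad \kappa_1\Psi(q^2a,a,y)=v(a;y) .
 \label{defv}
\end{equation}

We claim that $v$ obeys Eq.~(\ref{exch}) in the variables $y$, for $L\geq4$. The
exchange of $y_j$ and $y_{j+1}$ with $j<L-2$ is immediate, and the last exchange
follows from these once the rotation property is known. To prove the latter,
consider
\[
 \Psi(y_1,a,q^2a,y_2,\ldots)=R_1(a,y_1)R_2(q^2a,y_1)\,\iota_1v(a;y) .
\]
The left-hand side lies in the image of $\iota_2$, for the same reason as in
Eq.~(\ref{defv}). Each of the four operators $\kappa_2\iota_1$,
$\kappa_2e_1\iota_1$, $\kappa_2e_2\iota_1$ and $\kappa_2e_1e_2\iota_1$ is the
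identity, and their coefficients in $\kappa_2R_1R_2\iota_1$ add up to one. So
the left-hand side equals $\iota_2v(a;y)$. Applying $\rho$ and using
$\rho\iota_2=\iota_1\rho$, we get $v(a;y_2,\ldots,y_{L-2},y_1)=\rho\,v(a;y)$, as
claimed.

By Eq.~(\ref{rigid}), $v$ is a multiple of $\Psi'(y)$. Its component at
$\alpha_0$ is $\Delta(q^2a,y,a)$. As $\ell(q^2a,y_j)\ell(y_j,a)=-(y_j-qa)^2$
and $L-2$ is even, we find
\begin{equation}
 v(a;y)=(1-q^2)\,a\prod_{j}(y_j-qa)^2\;\Psi'(y) .
 \label{vformula}
\end{equation}
This also holds for $L=2$.

Now take $(z_1,z_2)=(a,q^2a)$. The inverse variables are $(q^2a',a')$ with
$a'=q/a$. By Eqs.~(\ref{adj}) and (\ref{defv}),
\[
 \langle\Psi(z^{-1}),\Psi(z)\rangle=\langle v(a';y^{-1}),v(a;y)\rangle .
\]
Using $(1-q^2)^2aa'=-3$ and writing $c=qa$, we obtain
\begin{equation}
 G_L(q^{-1}c,qc,y)=\prod_j\frac{(y_j-c)^4}{y_j^2c^2}\;G_{L-2}(y) .
 \label{recG}
\end{equation}

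\subsection{Factorisation of $G_L$ at infinity}

Let $L\geq4$, and let $z_1,z_2\to\infty$ with fixed ratio and fixed $y$. By
Eq.~(\ref{degrees}), the part of $\Psi(z_1,z_2,y)$ of degree $2L-3$ in
$(z_1,z_2)$ is $(z_1z_2)^{L-2}$ times a linear form in $z_1,z_2$. It is
therefore determined by its values on two lines.

On the line $z_2=q^2z_1$ we can use Eqs.~(\ref{defv}) and (\ref{vformula})
directly. On the line $z_1=q^2z_2$, rotation gives
$\Psi(z_1,y,z_2)=\iota_Lv(z_2;y)$, whence
\[
 \Psi(z_1,z_2,y)=R_2(y_1,z_2)R_3(y_2,z_2)\cdots R_{L-1}(y_{L-2},z_2)\,
 \iota_Lv(z_2;y) .
\]
The operator $R_i(y_j,z_2)$ tends to $B_i=e_i-q^2(1-e_i)$ as $z_2\to\infty$, and
to $B_i^{-1}$ as $z_2\to0$. Put
$\Lambda_\pm=B_2^{\pm1}B_3^{\pm1}\cdots B_{L-1}^{\pm1}\iota_L$. The part of
highest degree is then
\begin{equation}
 (z_1z_2)^{L-2}\bigl[\ell(z_2,z_1)\,\iota_1+\ell(z_1,z_2)\,\Lambda_+\bigr]
 \Psi'(y) .
 \label{top}
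\end{equation}
By the same argument, the part of lowest degree in $(z_1,z_2)$, which is linear,
equals
\begin{equation}
 \prod_jy_j^2\;\bigl[\ell(z_2,z_1)\,\iota_1+\ell(z_1,z_2)\,\Lambda_-\bigr]
 \Psi'(y) .
 \label{bottom}
\end{equation}
Comparison with the second relation in Eq.~(\ref{defv}) shows that
$\kappa_1\Lambda_\pm\Psi'=\Psi'$.

The leading term of $G_L$ comes from pairing Eq.~(\ref{bottom}), taken at the
inverse variables, with Eq.~(\ref{top}). Four pairings occur. By
Eq.~(\ref{adj}), the three that involve $\iota_1$ all equal
$\langle\Psi'(y^{-1}),\Psi'(y)\rangle$. In the pairing of $\Lambda_-$ with
$\Lambda_+$ the self-adjoint operators $B_i^{\pm1}$ cancel, and we get $\xi$
times the same quantity. These weights $1,1,1,\xi$ are exactly those of the case
$L=2$. Therefore
\begin{equation}
 G_L(z_1,z_2,y)=\prod_j\frac{z_1z_2}{y_j^2}\,
 \bigl[G_2(z_1,z_2)\,G_{L-2}(y)+o(1)\bigr] .
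 \label{factG}
\end{equation}

\subsection{Expression of $G_L$ as a determinant}

Introduce the kernel
\begin{equation}
 k(z,w)=\frac{X}{\omega z+\omega^{-1}w}+\frac{X^{-1}}{\omega^{-1}z+\omega w},
\end{equation}
whose two denominators have product $zw\,d(z,w)$. Set $D_0=1$ and
\begin{equation}
 D_L(z;X)=\prod_{i<j}\frac{z_iz_j\,d(z_i,z_j)^2}{(z_i-z_j)^2}\;\det M,
 \qquad M_{ij}=z_i\,k(z_i,z_j) .
 \label{defD}
\end{equation}
This is a determinant of the Izergin--Korepin type \cite{ICK}, similar to those
of Ref.~\cite{kuperberg}. We check that it shares all the properties found for
$G_L$.

\begin{enumerate}
\item $D_L$ is symmetric and homogeneous of degree zero. The determinant has a
double zero at $z_i=z_j$, where two rows and two columns coincide. It has at
most a double pole at $z_j=q^2z_i$, which comes from $M_{ij}$ and $M_{ji}$. The
entries of $M$ stay bounded as $z_i\to0$. Hence $(z_1\cdots z_L)^{L-1}D_L$ is a
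homogeneous polynomial of degree $L(L-1)$.

\item Let $z_2\to q^2z_1=-\omega^2z_1$. Only the terms containing
$-M_{12}M_{21}$ survive, and the singular part of this product is
$-z_1z_2/(\omega z_1+\omega^{-1}z_2)^2$. Together with the factor $(i,j)=(1,2)$
in Eq.~(\ref{defD}), it contributes
\[
 -\frac{(\omega^{-1}z_1+\omega z_2)^2}{(z_1-z_2)^2}=1 .
\]
For $(z_1,z_2)=(q^{-1}c,qc)$ we have $y_jz_1d(z_1,y_j)=(y_j-c)(y_j-z_2)$, and
likewise with $z_1$ and $z_2$ exchanged. The two factors that link $y_j$ to
$z_1$ and $z_2$ thus give $(y_j-c)^4/(y_jc)^2$. So $D_L$ obeys
Eq.~(\ref{recG}).

\item As $z_1,z_2\to\infty$ with fixed ratio, the entries $M_{ij}$ with
$j\leq2<i$ tend to zero and all others stay bounded. The matrix becomes block
triangular, and $D_L$ obeys Eq.~(\ref{factG}).

\item For $L=2$, write $d=d(z_1,z_2)$. Then $M_{11}M_{22}=(2+\xi)/3$ and
$M_{12}M_{21}=\xi/d+(d+3)/d^2$, while the prefactor is $d^2/(d-3)$. This gives
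$D_2=1+(2+\xi)d/3$, which is $G_2$ by Eq.~(\ref{G2}).
\end{enumerate}

Suppose now that $L\geq4$ and $G_{L-2}=D_{L-2}$. By Eq.~(\ref{recG}) and
symmetry, $G_L-D_L$ vanishes whenever $z_j=q^2z_i$ with $i\neq j$. The
polynomial $(z_1\cdots z_L)^{L-1}(G_L-D_L)$ is then divisible by
$\prod_{i<j}(z_i^2+z_iz_j+z_j^2)$, which has the same degree. Hence
\[
 G_L-D_L=C\prod_{i<j}d(z_i,z_j)
\]
with $C$ independent of $z$. Divide by $\prod_jz_1z_2/y_j^2$ and let
$z_1,z_2\to\infty$. The left-hand side tends to zero by Eq.~(\ref{factG}). The
right-hand side tends to $C\,d(z_1,z_2)\prod_{i<j}d(y_i,y_j)$, so $C=0$. Thus
$G_L=D_L$ for all even $L$, and Eq.~(\ref{FG}) gives
\begin{equation}
 F_L(\xi)=D_L(z;X)/D_L(z;\omega)
 \label{inhom}
\end{equation}
for arbitrary column probabilities $p_j\in(0,1)$.

\subsection{The homogeneous case}
\label{sec:hom}

For a kernel $k(z,w)$ analytic near $(1,1)$, the ratio
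\[
 \det\bigl[k(z_i,w_j)\bigr]\Big/\prod_{i<j}(z_i-z_j)(w_i-w_j)
\]
tends, as all variables tend to $1$, to the determinant of the first $L\times L$
Taylor coefficients of $k$. We may change the local coordinates, and multiply
$k$ by non-vanishing functions of $z$ and of $w$. If these operations do not
involve $X$, they only multiply the limit by a non-zero constant, which cancels
in Eq.~(\ref{inhom}).

In the spirit of Ref.~\cite{BDZ}, we choose the coordinates
\[
 z=\frac{1+qs}{1+q^{-1}s},\qquad w=\frac{1+q^{-1}t}{1+qt} .
\]
Direct substitution gives
\begin{equation}
 k(z,w)=\frac{(1+q^{-1}s)(1+qt)}{\sqrt3}
 \left[\frac X{1-s-t}+\frac{X^{-1}}{1-st}\right] .
\end{equation}
The matrix of Taylor coefficients of the bracket is $X\Pi+X^{-1}I$. This proves
Eq.~(\ref{main}).

Comparing with Eq.~(\ref{defK}), we have found the characters:
\begin{equation}
 K_k=\frac{{\rm tr}\,\bigwedge^{n+k}\Pi}{A_L},\qquad -n\leq k\leq n .
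 \label{Ktrace}
\end{equation}
The numerator is the sum of the principal minors of $\Pi$ of order $n+k$.
Eq.~(\ref{invK}) then yields every $Z_m$.

The matrix $\Pi$ is positive definite, since
$\binom{i+j}i=\sum_l\binom il\binom jl$. The zeros of $F_L$ are thus of the form
$\xi=-\lambda-\lambda^{-1}$ with $\lambda>0$ an eigenvalue of $\Pi$. It follows
that $F_L(\xi)>0$ for $\xi>-2$, and that $N$ has the law of a sum of $n$
independent Bernoulli variables.

As an illustration, take $L=4$. The sums of principal minors are $1,29,72,29,1$,
so that $K_0=72/100$, $K_1=29/100$ and $K_2=1/100$. Eq.~(\ref{invK}) gives
\[
 Z_0=\frac{70}{100},\qquad Z_1=\frac{29}{100},\qquad Z_2=\frac1{100} .
\]
This can be checked directly. Label the states by $h_1h_2h_3h_4$. By
Eq.~(\ref{divdiff}), the states $0101$ and $1010$ have probability $3/10$, and
the other four have probability $1/10$. We have $N=2$ only for the pair
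$(1012,1012)$. We have $N=1$ when $0101$ is glued to itself, or in either order
to one of $2101$, $0121$, $1012$, and when $2101$ or $0121$ is glued to itself.
These pairs have total probability $(9+18+2)/100$.

\section{Behaviour at large circumference}
\label{sec4}

In this section the model is homogeneous, and $\xi>-1$ is fixed. The letters $C$
and $c$ denote positive constants that may depend on $\xi$ but not on $L$.

\subsection{Reduction to a determinant of Szeg\H o type}

We take the limit of Eq.~(\ref{inhom}) once more, now in the coordinates
$z=e^a$, $w=e^b$. The formula
\begin{equation}
 \int_{\mathbb R}\frac{e^{iux}}{\cosh\pi x}\,dx=\frac1{\cosh(u/2)},
 \qquad |{\rm Im}\,u|<\pi,
 \label{fourier}
\end{equation}
gives
\[
 \sqrt{zw}\,k(z,w)=\int_{\mathbb R}e^{i(a-b)x}\,W_\theta(x)\,dx,\qquad
 W_\theta(x)=\frac{\cosh(\pi x/3-i\theta/2)}{\cosh\pi x} .
\]
Hence $F_L(\xi)=H[W_\theta]/H[W_{\pi/3}]$, where $H[W]$ is the Hankel
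determinant $\det[\int x^{i+j}W(x)dx]_{0\leq i,j<L}$.

Replace $x$ by $3x/2-3i\theta/(4\pi)$. As $|{\rm Re}\,\theta|<2\pi/3$, the
contour can be moved without crossing the poles at $\pm i/2$. This affine
substitution multiplies $H$ by a factor independent of $\theta$. The weight
becomes $g(x)/(2\cosh\pi x)$, with
\begin{equation}
 g(x)=2\cosh(\pi x)\,\frac{\cosh(\pi x/2-s)}{\cosh(3\pi x/2-s)},
 \qquad s=\frac{3i\theta}4 .
 \label{defg}
\end{equation}
Both $g-1$ and $g'$ are $O(e^{-\pi|x|})$. If $s$ is real, then $g>0$. If
$s=i\sigma$, then $0\leq\sigma<\pi/2$. In that case the numerator and the
denominator of the fraction have positive real parts, and their arguments have
the same sign and are at most $\sigma$ in modulus. So $|\arg g|\leq\sigma$. In
both cases
\begin{equation}
 {\rm Re}\,g(x)\geq c>0\qquad\mbox{for all real }x .
 \label{sector}
\end{equation}

We also need the integral $J(\theta)=\int\log g\,dx$. Its derivative with
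respect to $s$ is
\[
 \int_{\mathbb R}\bigl[\tanh(3\pi x/2-s)-\tanh(\pi x/2-s)\bigr]dx
 =-\frac{4s}{3\pi}+\frac{4s}\pi=\frac{8s}{3\pi} .
\]
Therefore
\begin{equation}
 J(\theta)=J(0)-\frac{3\theta^2}{4\pi} .
 \label{J}
\end{equation}

The weight $1/\cosh\pi x$ belongs to the Meixner--Pollaczek polynomials, whose
relevance to six-vertex determinants is known from Ref.~\cite{CP}. They are
defined by
\[
 \sum_{j\geq0}P_j(x)\,t^j=(1+t^2)^{-1/2}e^{2x\arctan t} .
\]
By Eq.~(\ref{fourier}), the functions $\varphi_j=P_j/\sqrt{\cosh\pi x}$ are
orthonormal in $L^2({\mathbb R})$. The generating function also gives
\begin{equation}
 2x\,\varphi_j=(j+1)\varphi_{j+1}+j\,\varphi_{j-1} .
 \label{three}
\end{equation}
Let ${\cal P}$ be the orthogonal projection onto the span of
$\varphi_0,\ldots,\varphi_{L-1}$, and identify a function with the operator of
multiplication by it. Then
\begin{equation}
 F_L(\xi)=\frac{{\cal D}_L(\theta)}{{\cal D}_L(\pi/3)},\qquad
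 {\cal D}_L(\theta)=\det({\cal P}g{\cal P}),
 \label{szego}
\end{equation}
the determinant being taken on the range of ${\cal P}$.

\subsection{Estimates on the projection}

We need two estimates, one for the diagonal of the kernel of ${\cal P}$ and one
for its commutators.

For the first, apply Eq.~(\ref{fourier}) to the generating function and invert
the Fourier transform:
\[
 \frac{P_j(x)}{\cosh\pi x}=\frac{i^j}{2\pi}\int_{\mathbb R}f_j(u)e^{-iux}du,
 \qquad f_j(u)=\frac{\tanh^j(u/2)}{\cosh(u/2)} .
\]
For $j\geq1$ we compare $f_j(u)$ with $b_j(u)+(-1)^jb_j(-u)$, where
$b_j(u)=2e^{-u/2}\exp(-2je^{-u})$.

Let $|{\rm Im}\,u|\leq3\pi/8$ and ${\rm Re}\,u\geq0$, and put $\zeta=e^{-u}$.
Then $|\zeta|\leq1$, ${\rm Re}\,\zeta\geq c|\zeta|$, and
$f_j=2\zeta^{1/2}(1-\zeta)^j/(1+\zeta)^{j+1}$. The numbers
$(1-\zeta)/(1+\zeta)$ and $e^{-2\zeta}$ have modulus at most $e^{-c|\zeta|}$ and
differ by $O(|\zeta|^3)$. Hence
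\[
 |f_j(u)-b_j(u)|\leq C|\zeta|^{1/2}\bigl(|\zeta|+j|\zeta|^3\bigr)e^{-cj|\zeta|},
 \qquad |b_j(-u)|\leq2|\zeta|^{-1/2}e^{-cj/|\zeta|} .
\]
Both bounds have integral $O(j^{-3/2})$ with respect to ${\rm Re}\,u$. The half
${\rm Re}\,u\leq0$ is treated by parity. Move the contour to
${\rm Im}\,u=-(3\pi/8)\,{\rm sgn}\,x$. The difference between $f_j$ and its
approximation then has Fourier transform $O(j^{-3/2}e^{-3\pi|x|/8})$.

The Fourier transform of $b_j$ is $2(2j)^{-1/2-ix}\Gamma(\frac12+ix)$, and
$|\Gamma(\frac12+ix)|^2=\pi/\cosh\pi x$. With
$\gamma(x)=\arg\Gamma(\frac12+ix)$ we obtain, uniformly in $x$ and $j\geq1$,
\[
 \varphi_j(x)=\sqrt{\frac2{\pi j}}\,
 \cos\Bigl(\frac{j\pi}2-x\log2j+\gamma(x)\Bigr)
 +O\bigl(j^{-3/2}e^{\pi|x|/8}\bigr) .
\]
We square this and sum over $j$. The partial sums of $\sum_j(-1)^jj^{-1-2ix}$
are $O(1+|x|)$, as one sees by grouping consecutive terms. This gives the first
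estimate:
\begin{equation}
 \sum_{j<L}\varphi_j(x)^2=\frac{\log L}\pi+O\bigl(e^{\pi|x|/4}\bigr) .
 \label{diag}
\end{equation}

For the second estimate, fix $j\geq1$. Let $v_l$ and $v'_l$ be the scalar
products of $\varphi_l$ with $\varphi_j/(1+x^2)$ and $x\varphi_j/(1+x^2)$
respectively. Bessel's inequality gives $\sum_l(v_l^2+v_l'^2)\leq v_j$. By
Eq.~(\ref{three}),
\[
 |v_{l-1}|\leq(1+1/l)|v_{l+1}|+2|v'_l|/l .
\]
Choose $m\in\{1,\ldots,j\}$ with $v_{j+2m}^2\leq v_j/j$, and apply this
inequality for $l=j+1,j+3,\ldots,j+2m-1$. The product of the factors $1+1/l$ is
at most $e$, so Cauchy--Schwarz yields $v_j\leq3e\sqrt{v_j/j}$. That is,
\begin{equation}
 \int_{\mathbb R}\frac{\varphi_j(x)^2}{1+x^2}\,dx\leq\frac{9e^2}j .
 \label{resolvent}
\end{equation}

Now let $f$ be a function such that $f$ and $f'$ are $O(e^{-\pi|x|})$. Treating
the cases $|x-y|\leq1$ and $|x-y|>1$ separately, one finds
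\[
 \left|\frac{f(x)-f(y)}{x-y}\right|\leq\frac C{(1+|x|)(1+|y|)} .
\]
By the Christoffel--Darboux formula, the kernel of ${\cal P}$ is
\[
 \frac L2\,\frac{\varphi_L(x)\varphi_{L-1}(y)-\varphi_{L-1}(x)\varphi_L(y)}{x-y} .
\]
Together with Eq.~(\ref{resolvent}), this bounds the Hilbert--Schmidt norm of
the commutator:
\begin{equation}
 \bigl\|[{\cal P},f]\bigr\|_2^2\leq CL^2
 \int\frac{\varphi_L(x)^2}{1+x^2}\,dx\int\frac{\varphi_{L-1}(y)^2}{1+y^2}\,dy
 \leq C' .
 \label{comm}
\end{equation}

\subsection{The nesting exponents}

We use the standard comparison of a determinant with a trace, as in
Ref.~\cite{LS}. For $0\leq\tau\leq1$, put
\[
 g_\tau=1+\tau(g-1),\qquad h_\tau=(g-1)/g_\tau,\qquad
 U_\tau={\cal P}g_\tau{\cal P} .
\]
By Eq.~(\ref{sector}), ${\rm Re}\,g_\tau$ is bounded below by a positive
constant. So $U_\tau$ is invertible on the range of ${\cal P}$, with
$\|U_\tau^{-1}\|\leq C$. From
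\[
 {\cal P}(g-1){\cal P}=U_\tau\,{\cal P}h_\tau{\cal P}
 +{\cal P}g_\tau(1-{\cal P})h_\tau{\cal P}
\]
we get
\[
 \frac d{d\tau}\log\det U_\tau={\rm tr}({\cal P}h_\tau{\cal P})
 +{\rm tr}\bigl(U_\tau^{-1}{\cal P}g_\tau(1-{\cal P})h_\tau{\cal P}\bigr) .
\]
The last term is at most
$C\,\|[{\cal P},g_\tau]\|_2\,\|[{\cal P},h_\tau]\|_2$ in modulus. This is bounded
uniformly in $L$ and $\tau$, by Eq.~(\ref{comm}) applied to $g_\tau-1$ and to
$h_\tau$.

We integrate over $\tau$, using $\int_0^1h_\tau\,d\tau=\log g$. Since
$\log g=O(e^{-\pi|x|})$, Eq.~(\ref{diag}) gives
\begin{equation}
 \log{\cal D}_L(\theta)=\int\log g(x)\sum_{j<L}\varphi_j(x)^2\,dx+O(1)
 =\frac{J(\theta)}\pi\log L+O(1) .
\end{equation}
We know from section~\ref{sec:hom} that $F_L(\xi)>0$. Eqs.~(\ref{J}) and
(\ref{szego}) therefore give
\[
 \log F_L(\xi)=-\frac3{4\pi^2}\Bigl(\theta^2-\frac{\pi^2}9\Bigr)\log L+O(1),
\]
which is Eq.~(\ref{asym}). At $\theta=\pi/2$ it reads
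\begin{equation}
 Z_0\asymp L^{-5/48} .
 \label{Z0}
\end{equation}

\subsection{The one-arm probability in the plane}

If the cluster of $o$ contains a non-contractible circuit, no contractible loop
can enclose $o$. If it contains none, its outer hull is such a loop. So $Z_0$ is
the probability that the cluster of $o$ contains a non-contractible circuit. We
measure distances in units of the tile side. For large $L$, the disc of radius
$L/4+2$ around $o$ is isometric to a disc in the plane. Hence
$Z_0\leq\varrho(L/4)$.

For the converse we use two classical facts \cite{grimmett}. By Harris's
inequality, increasing events are positively correlated. By the
Russo--Seymour--Welsh theorem, a large rectangle of fixed aspect ratio and
orientation is crossed lengthwise by an open path with probability bounded away
from zero. Consider the following three increasing events:
\begin{enumerate}
\item $o$ is connected to distance $L/4$.
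\item An open circuit surrounds $o$ in the annulus of radii $L/8$ and $L/4$.
\item An open non-contractible circuit lies in the band of half-width $L/16$
around the horizontal circle through $o$.
\end{enumerate}
Each of the last two is implied by the crossings of a bounded number of
rectangles, so its probability is at least $c$. When all three events occur, the
circuit in the annulus meets both the arm and the non-contractible circuit, and
so $N=0$. Thus $Z_0\geq c^2\varrho(L/4)$.

We conclude from Eq.~(\ref{Z0}) that $\varrho(L/4)\asymp L^{-5/48}$ for even
$L$. As $\varrho$ is monotone, this proves Eq.~(\ref{onearm}).

\section{Conclusion}

We have obtained a decomposition into characters, similar to that of Ref.~\cite{RJ}, for the
loops that surround a point of a cylinder, at $Q=1$. The characters are given by
Eq.~(\ref{Ktrace}). This establishes the Mitra--Nienhuis formula for every even
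circumference, and Eq.~(\ref{inhom}) extends it to column-dependent
probabilities. The formula can be analysed with bounded error at large $L$. As a
result, the one-arm probability of critical bond percolation on $\mathbb Z^2$ is
a pure power up to constants, with no logarithmic or other slowly varying
correction.

Several questions are left open. We have not treated odd circumferences, for
which the chessboard colouring does not exist. We have not shown that the ratio
of the two sides of Eq.~(\ref{asym}) converges, as the expansion conjectured in
Ref.~\cite{MN} predicts. The range $-2<\xi\leq-1$ also escapes the argument of
section~\ref{sec4}, because the shifted contour meets a pole at
$\theta=2\pi/3$. Finally, the method relies on the transfer matrix being
stochastic, and we do not know what replaces $\Pi$ at other values of $Q$.

\end{document}
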